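# Sharp local integrability and maximum principle for the complex Hessian operator via subrepresentation and DeGiorgi iteration

Claude

*Autonomous unpublished manuscript*

*2020 Mathematics Subject Classification.* Primary 32U05, 32W20. Secondary 35J70, 46E30.

**Abstract.** We prove Błocki's conjecture that an $m$-subharmonic function on an open subset of $\mathbb C^n$, $m<n$, lies in $L^p_{loc}$ for every $p<\frac{nm}{n-m}$. At the critical exponent we obtain a weak type estimate with a logarithmic loss. We also prove the volume-capacity and Sobolev inequalities for the complex Hessian operator at their critical exponents. It follows that densities in $L^{n/m}(\log L)^\alpha$ have bounded potentials when $\alpha>n-1$, and we show that this fails for $\alpha=n-1$.

The proofs come in two stages. An abstract stage derives these results from one subrepresentation inequality. A geometric stage derives that inequality from the facial structure of the Gårding cone.

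## Preface

The basic inequalities for the complex Hessian operator have mostly been obtained by comparison with the Monge–Ampère operator, and the comparison loses exponents. Here we regard the Hessian operator as a family of linear divergence form operators whose ellipticity is not controlled at all.

Our approach resembles the work of Korobenko, Rios, Sawyer and Shen [KRSS] on infinitely degenerate equations. We share two ideas with it. The first is to telescope averages into a subrepresentation formula whose right side can be far smaller than the classical one. The second, which we take from [KRSS], is to iterate on a logarithmic scale, using polynomially accumulating cutoff functions and levels whose increments are merely summable. The theorems of [KRSS] do not themselves apply, because our operators have no prescribed control geometry.

# Part 1. Overview

For the real Hessian operators, the sharp integrability of admissible functions is due to Trudinger and Wang [TW], and the critical Sobolev inequality to Wang [W]. The local theory in [TW] rests on gradient estimates. These fail in the complex setting, where $\log|z_1|$ is always admissible and its gradient is not square integrable.

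In 2005 Błocki [B] proved that $m$-subharmonic functions lie in $L^p_{loc}$ for $p<\frac n{n-m}$, and conjectured the range $p<\frac{nm}{n-m}$. Dinew and Kołodziej [DK] confirmed this for functions with relatively compact sublevel sets, and Åhag and Czyż [AC1] did so in the Cegrell classes. To our knowledge, Błocki's exponent has remained the best one for arbitrary functions. Fang [F1] extended it to Hermitian manifolds.

The volume-capacity inequality of [DK] and the Sobolev inequality of [AC1] hold strictly below the critical exponents. Bounded solutions for densities in $L^{n/m}(\log L)^\alpha$ were obtained for $\alpha>2n$ in [AC2]. The range $\alpha>n$ follows by comparison with Kołodziej's theorem [K]; see [F2].

Our main observation is a dichotomy at each point and each scale. Either the average of the complex Hessian lies well inside the Gårding cone, or the function nearly obeys Lelong's monotonicity formula, as if it were plurisubharmonic. In the first case the Hessian measure controls the function. In the second case it can grow only logarithmically.

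## Chapter 1. Introduction

The case $m=1$ is classical, so we assume throughout that $2\le m<n$. Set
$$a=\frac{2n}m-2,\qquad p_*=\frac{nm}{n-m}=\frac{2n}a .$$
We write $Hu=(u_{j\bar k})$ for the complex Hessian, $\Delta u=\operatorname{tr}Hu$, and $B_r=B(0,r)$. Constants $C$ may change from line to line. They never depend on the functions being estimated or on the scale index $j$.

For a Hermitian matrix $A$, let $\sigma_k(A)$ be the $k$-th elementary symmetric function of its eigenvalues, and let
$$\Gamma_k=\{A:\sigma_1(A)\ge0,\dots,\sigma_k(A)\ge0\}.$$
On $\Gamma_2\supset\Gamma_m$ the Hilbert–Schmidt norm satisfies $\|A\|\le\operatorname{tr}A$. Let $S$ be the symmetric $m$-linear form with $S(A,\dots,A)=\sigma_m(A)/\binom nm$. We use two standard facts from Gårding's theory [G].

- **(A1)** $\Gamma_k$ is a closed convex cone containing the nonnegative matrices. A matrix $A\in\Gamma_k$ is an interior point if and only if $\sigma_k(A)>0$. In that case $t\mapsto\sigma_k(tA-B)$ has only real zeros for every Hermitian $B$. Moreover $S\ge0$ on $\Gamma_m\times\dots\times\Gamma_m$.
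- **(A2)** Compression to a subspace of codimension $\rho<k$ maps $\Gamma_k$ into $\Gamma_{k-\rho}$, and interior points to interior points.

**Definition 1.** A locally integrable subharmonic function is *$m$-subharmonic* if the Hessians of its mollifications take values in $\Gamma_m$.

For smooth $u$ the Hessian measure is $\mu_m[u]=S(Hu,\dots,Hu)\,dz$. It extends to locally bounded $m$-subharmonic functions, where it is superadditive and continuous under uniform convergence [B]. The capacity of a Borel subset $E$ of a bounded open set $\Omega$ is
$$\operatorname{cap}(E,\Omega)=\sup\{\mu_m[v](E):v\text{ is $m$-subharmonic in }\Omega,\ -1\le v\le0\}.$$

The following results are in [B], [DK] and [L]. They are not needed for Błocki's conjecture.

- **(P1)** Let $u,v$ be bounded and $m$-subharmonic in a bounded open set, with $\liminf(u-v)\ge0$ at the boundary. Then $\mu_m[v](\{u<v\})\le\mu_m[u](\{u<v\})$. If also $\mu_m[u]\le\mu_m[v]$, then $u\ge v$.
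- **(P2)** Let $E\subset B_R$ be compact. Let $h$ be the upper regularized supremum of the $m$-subharmonic $v\le0$ in $B_R$ with $v\le-1$ on $E$. Then $h$ is $m$-subharmonic, tends to $0$ at $\partial B_R$, equals $-1$ a.e. on $E$, and satisfies $\mu_m[h](B_R)=\operatorname{cap}(E,B_R)$.
- **(P3)** Let $\Omega$ be bounded and strictly $m$-pseudoconvex, meaning that it has a smooth defining function whose Hessian is interior to $\Gamma_m$ on $\overline\Omega$. For bounded $f\ge0$ and $g\in C(\partial\Omega)$, there is an $m$-subharmonic $u\in C(\overline\Omega)$ with $\mu_m[u]=f\,dz$ and $u=g$ on $\partial\Omega$.

The depth of $A\in\Gamma_m$ inside the cone is measured by
$$\kappa(A)=\max\{t:A-tI\in\Gamma_m\}.$$
This function is continuous, homogeneous and superadditive. It satisfies $0\le\kappa(A)\le\operatorname{tr}A$ and vanishes exactly on $\partial\Gamma_m$. By (A1), for matrices in $\Gamma_m$,
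$$\kappa(A)\,S(I,A_2,\dots,A_m)\le S(A,A_2,\dots,A_m),\qquad \kappa(A)^m\le S(A,\dots,A).\tag{1.1}$$

## Chapter 2. Subrepresentation, integrability, and maximum principle

Let $P(z)=c\,(1-|z|^2)_+$, with $c$ chosen so that $\int P=1$, and put $P_r(z)=r^{-2n}P(z/r)$. To a smooth $m$-subharmonic function $u$ we attach its averages, its Lelong ratios, and the depths of its averaged Hessians:
$$U_j=P_{2^{-j}}*u,\qquad \theta(r)=r^2P_r*\Delta u,\qquad \theta_j=\theta(2^{-j}),\qquad \kappa_j=\kappa(HU_j).$$

**Definition 2.** The *subrepresentation inequality* holds for $\Gamma_m$ if there are constants $C,N$ such that
$$\theta_{j+2}\le\theta_{j+1}+\eta\,\theta_j+C\eta^{-N}4^{-j}\kappa_j,\qquad 0<\eta\le1,\tag{2.1}$$
at $x$, whenever $u$ is smooth and $m$-subharmonic near $\overline{B(x,2^{-j})}$.

To explain the name, recall that the classical formula bounds $U_0-U_l$ by a multiple of $\sum_{j<l}4^{-j}\Delta U_j$. Summing (2.1) with $\eta=(j+1)^{-2}$ gives the bound
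$$Cl\Big(\theta_0+\sum_{j<l}(j+1)^{2N}4^{-j}\kappa_j\Big),$$
in which the trace has been replaced by the depth.

**Theorem 3 (abstract integrability).** *Assume (2.1).*

1. *Let $K$ be a compact subset of an open set $\Omega$, and let $1\le q<2$. Every $m$-subharmonic $u$ with $\|u\|_{L^1(\Omega)}\le1$ satisfies*
$$|\{z\in K:|u(z)|>t\}|\le C\,t^{-p_*}\ln^{m-1}(e+t)\quad(t>0),\qquad \|\nabla u\|_{L^q(K)}\le C,\tag{2.2}$$
*where $C=C(n,q,K,\Omega)$.*
2. *Every Borel subset $E$ of a bounded open set $\Omega$ satisfies*
$$|E|\le C(n)\operatorname{cap}(E,\Omega)^{\frac n{n-m}}.\tag{2.3}$$

Let $\Psi_\alpha(t)=t^{n/m}\ln^\alpha(e+t)$ and $\|f\|_{\Psi_\alpha}=\inf\{\lambda>0:\int_\Omega\Psi_\alpha(|f|/\lambda)\le1\}$.

**Theorem 4 (abstract maximum principle).** *Assume (2.3), and let $\alpha>n-1$. Let $u$ be bounded and $m$-subharmonic in a bounded open set $\Omega$, with $\liminf u\ge0$ at $\partial\Omega$ and $\mu_m[u]\le f\,dz$. Then*
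$$\sup_\Omega(-u)\le C(n,\alpha,|\Omega|)\,\|f\|_{\Psi_\alpha}^{1/m}.$$

We will show that (2.1) always holds. This yields the following unconditional theorems.

**Theorem 5 (Błocki's conjecture).** *The estimates (2.2) hold. In particular, every $m$-subharmonic function belongs to $L^p_{loc}$ for all $p<\frac{nm}{n-m}$, and to $W^{1,q}_{loc}$ for all $q<2$. Neither range can be enlarged.*

**Theorem 6.** *The inequality (2.3) holds. If $u$ is bounded and $m$-subharmonic in a bounded open set $\Omega$ and tends to $0$ at $\partial\Omega$, then*
$$\|u\|_{L^{n(m+1)/(n-m)}(\Omega)}^{m+1}\le C(n)\int_\Omega(-u)\,d\mu_m[u].\tag{2.4}$$

**Theorem 7.**

1. *Let $\Omega$ be bounded and strictly $m$-pseudoconvex, and let $\alpha>n-1$. If $f\ge0$, $\|f\|_{\Psi_\alpha}<\infty$ and $g\in C(\partial\Omega)$, then $\mu_m[u]=f\,dz$ has a unique $m$-subharmonic solution $u\in C(\overline\Omega)$ with boundary values $g$.*
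2. *On a ball there is $f\ge0$ with $\|f\|_{\Psi_{n-1}}<\infty$ for which $\mu_m[u]=f\,dz$ has no bounded $m$-subharmonic solution.*

**Remark 8.** We do not know whether the logarithm in (2.2) can be removed. For functions with zero boundary values, (5.1) below gives a weak type bound without it, in terms of the total Hessian mass.

## Chapter 3. Organization of the proofs

Part 2 proves Theorems 3 and 4, with (2.1) taken as a hypothesis. Part 3 describes the faces of $\Gamma_m$ and proves (2.1). That proof uses only Lemma 10 from Part 2, and Lemma 10 does not depend on (2.1). The last chapter deduces Theorems 5, 6 and 7 and gives the counterexample.

# Part 2. Abstract theory

Given smooth $m$-subharmonic functions $v_2,\dots,v_m$, define
$$Lw=S(Hw,Hv_2,\dots,Hv_m),\qquad \tau=S(I,Hv_2,\dots,Hv_m)\ge0.$$
The operator $L$ may degenerate to any order, and our estimates will be uniform in the $v_i$. The inequality to be played against (2.1) is the following one of Caccioppoli type, familiar from the Chern–Levine–Nirenberg estimates.

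**Proposition 9.** *If $w$ is smooth and $m$-subharmonic and $0\le\psi\in C_0^\infty$, then*
$$\int\psi\,\kappa(Hw)\,\tau\le\int\psi\,Lw\le\sup\|H\psi\|\int_{\operatorname{supp}\psi}|w|\,\tau .$$

*Proof.* The first inequality is (1.1). Up to a constant, $Lw\,dz$ is the product of $dd^cw$ with the closed form $dd^cv_2\wedge\dots\wedge dd^cv_m\wedge(dd^c|z|^2)^{n-m}$. Hence $\int\psi Lw=\int wL\psi$. The matrices $\|H\psi\|I\pm H\psi$ are nonnegative, so (A1) gives $|L\psi|\le\|H\psi\|\tau$. ∎

## Chapter 4. Local integrability

### 4.1. Averages

We will repeatedly use the following consequence of the convexity of $\Gamma_m$:
$$\text{both }\operatorname{tr}\int\varphi\,Hu\ \text{ and }\ \kappa\Big(\int\varphi\,Hu\Big)\text{ are nondecreasing in the weight }\varphi\ge0.\tag{4.1}$$
Put $g_{kl}(z)=(1-|z|^2)\delta_{kl}-\bar z_kz_l$. Part (2) of the next lemma is a form of Lelong's identity. Part (3) is the known monotonicity of the $m$-Lelong ratio (see [HL]).

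**Lemma 10.** *Let $u$ be smooth and $m$-subharmonic near the closures of the balls involved.*

1. *We have $0\le U_j-U_{j+1}\le C\theta_j$ and $|\nabla(U_j-U_{j+1})|\le C2^j\theta_j$.*
2. *For all indices $i,j,k,l$,*
$$\int_{B_1}\big(g_{kl}\,u_{i\bar j}-g_{il}\,u_{k\bar j}\big)=0.\tag{4.2}$$
*At the origin, $\theta'(1)=2cJ$, where $J=\int_{B_1}\sum_{j,k}u_{j\bar k}z_j\bar z_k$.*
3. *We have $\theta_{j+1}\le2^a\theta_j$.*

*Proof.* (1) Let $Q=c(1-|z|^2)_+^2$, so that $0\le Q\le P$ and $\nabla Q=-4zP$. Integration by parts gives $\partial_r(P_r*u)=r\,Q_r*\Delta u$. Integrate this over $2^{-j-1}\le r\le2^{-j}$, where $P_r\le4^nP_{2^{-j}}$.

(2) We have $g_{kl}=\partial_k[(1-|z|^2)z_l]$, and the function in brackets vanishes on $\partial B_1$. So both terms in (4.2) integrate to $-\int_{B_1}(1-|z|^2)z_l\,u_{ik\bar j}$. Taking $l=k$ and $j=i$ and summing gives
$$J=\int_{B_1}\big[|z|^2-(n-1)(1-|z|^2)\big]\Delta u.\tag{4.3}$$
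Differentiating $\theta(r)=c\,r^{2-2n}\int_{B_r}(1-|z|^2/r^2)\Delta u$ at $r=1$ gives $2c$ times the same integral.

(3) Let $E$ be a rank one orthogonal projection and $D=I-\frac nmE$. Then $\sigma_k(D)=\binom nk(1-\frac km)$, so $D\in\Gamma_m$. Since $S$ vanishes when two of its arguments equal $E$, every $X\in\Gamma_m$ satisfies
$$0\le S(X,D,\dots,D)=\frac{\operatorname{tr}X}n-\frac{m-1}{m(n-1)}\big(\operatorname{tr}X-\operatorname{tr}XE\big).$$
Thus $X\ge-\lambda(\operatorname{tr}X)I$ with $\lambda=\frac{n-m}{n(m-1)}$. By (4.3),
$$cJ\ge-\lambda c\int_{B_1}|z|^2\Delta u=-\lambda\big(cJ+(n-1)\theta(1)\big).$$
This says that $\theta'(1)\ge-a\theta(1)$. By translation and scaling, $r^a\theta(r)$ is nondecreasing. ∎

Call $u$ *normalized* if it is smooth and $m$-subharmonic in $B_5$ and $\|u\|_{L^1(B_5)}\le1$. Testing against a cutoff function gives $\int_{B_4}\Delta u\le C$. Hence $|U_0|+\theta_0\le C$ on $B_3$, and Lemma 10 gives
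$$|U_j|+\theta_j\le C_02^{aj}\quad\text{on }B_3,\qquad j\ge0.\tag{4.4}$$

### 4.2. Iteration over accumulating balls

The pointwise bound (4.4) grows exponentially in $j$. We now show that the average of $|U_j|$ against any of the weights $\tau$ grows only linearly.

**Proposition 11.** *Assume (2.1). Let $u$ be normalized, let $v_2,\dots,v_m$ be smooth and $m$-subharmonic in $B_4$, and let $2\le R<R'\le3$. Then*
$$\int_{B_R}\big(|U_j|\,\tau+LU_j\big)\le C(j+1)\int_{B_{R'}}\tau,\qquad C=C(n,R,R').$$

*Proof.* As in [KRSS], choose radii $R_j$ decreasing from $R_0=R'$ to $(R+R')/2$, with $R_j-R_{j+1}$ proportional to $(j+1)^{-2}$. Choose $0\le\psi_j\in C_0^\infty(B_{R_j})$ with $\psi_j=1$ on $B_{R_{j+1}}$ and $\|H\psi_j\|\le C(j+1)^4$. Set
$$T=\int_{B_{R'}}\tau,\qquad Y_j=T+\max_{0\le i\le j}\int_{B_{R_i}}\theta_i\,\tau .$$
By (4.4), $Y_1\le CT$. Telescoping with Lemma 10(1) gives
$$\int_{B_{R_j}}|U_j|\,\tau\le C(j+1)Y_j.\tag{4.5}$$
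Proposition 9, applied to $U_j$ and $\psi_j$, then gives
$$\int_{B_{R_{j+1}}}\kappa_j\,\tau\le C(j+1)^5Y_j .$$
Take $\eta=(j+1)^{-2}$ in (2.1), multiply by $\tau$, and integrate over $B_{R_{j+2}}$. We obtain
$$Y_{j+2}\le\Big(1+(j+1)^{-2}+C(j+1)^{2N+5}4^{-j}\Big)Y_{j+1}.$$
The product of these factors converges, so $Y_j\le CT$ for all $j$. Now (4.5) bounds the integral of $|U_j|\tau$ over $B_{(R+R')/2}$. One more application of Proposition 9, with a fixed cutoff function, bounds $\int_{B_R}LU_j$. ∎

**Corollary 12.** *Assume (2.1). If $u$ is normalized, then*
$$\int_{B_2}\kappa_j^m\le\mu_m[U_j](B_2)\le C(j+1)^{m-1},\qquad \int_{B_2}|U_j|\,\Delta U_j\le C(j+1).$$

*Proof.* Let $S_k$ be the value of $S$ on $k$ copies of $HU_j$ and $m-k$ copies of $I$. Then $\int_{B_3}S_1=\frac1n\int_{B_3}\Delta U_j\le C$. For $2\le k\le m$, take $v_2=\dots=v_k=U_j$ and let the other $v_i$ equal $|z|^2$. Then $\tau=S_{k-1}$ and $LU_j=S_k$.

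Applying Proposition 11 successively for $k=2,\dots,m$, on balls with radii decreasing from $3$ to $2$, bounds $\int_{B_2}S_m$. Together with (1.1) this is the first assertion. The second is Proposition 11 for $k=2$. ∎

### 4.3. The weak type estimate

**Proposition 13.** *Assume (2.1). Let $u$ be normalized, let $b\ge0$, and suppose that $\int_{B_2}\kappa_j^m\le\Lambda(j+1)^b$ for all $j\ge0$. Then*
$$|\{z\in B_1:|u(z)|>t\}|\le C(n,\Lambda,b)\,t^{-p_*}\ln^b(e+t),\qquad t>0.$$

*Proof.* Let $k\ge2$ be an integer to be chosen. Until it is fixed, only constants written $C_k$ depend on it.

Let $y\in B_2$ and $x\in B'=B(y,2^{-j-2})$. Apply (2.1) at $x$ with $\eta=1/k$, at the indices $j+1,\dots,j+k-2$. Each step multiplies the running maximum of the $\theta_i$ by at most $1+1/k$ and adds a term involving $\kappa_i$. Therefore
$$\theta_{j+k}(x)\le e\max\{\theta_{j+1}(x),\theta_{j+2}(x)\}+C_k4^{-j}\max_{j<i\le j+k}\kappa_i(x).$$
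For $i>j$ we have $P_{2^{-i}}(x-\cdot)\le C4^{n(i-j)}P_{2^{-j}}(y-\cdot)$. By (4.1),
$$\sup_{B'}\theta_{j+k}\le C\theta_j(y)+C_k4^{-j}\kappa_j(y).\tag{4.6}$$
On the other hand, Fubini's theorem gives
$$\frac1{|B'|}\int_{B'}\theta_{j+k}\le\frac{4^{-j-k}}{|B'|}\int_{B(y,\frac342^{-j})}\Delta u\le C4^{-k}\theta_j(y).\tag{4.7}$$
Put $s=(2n-1)/a$, and note that $s>m$. Combining (4.6) and (4.7),
$$\frac1{|B'|}\int_{B'}\theta_{j+k}^s\le C4^{-k}\theta_j(y)^s+C_k\big(4^{-j}\kappa_j(y)\big)^s.\tag{4.8}$$

We have $4^{-j}\kappa_j\le\theta_j\le C_02^{aj}$ and $a(s-m)-2m=-1$. So the hypothesis yields
$$\int_{B_2}(4^{-j}\kappa_j)^s\le C2^{aj(s-m)}4^{-jm}(j+1)^b=C2^{-j}(j+1)^b.$$
Let $Z_j=2^j\int_{B_{1+2^{-j}}}\theta_j^s$. The ball $B_{1+2^{-j}}$ contains the $2^{-j-2}$-neighbourhood of $B_{1+2^{-j-k}}$. Integrating (4.8) over $y\in B_{1+2^{-j}}$ therefore gives
$$Z_{j+k}\le C2^{-k}Z_j+C_k(j+1)^b .$$
Fix $k$ so that $C2^{-k}\le\frac12$. The numbers $Z_0,\dots,Z_{k-1}$ are bounded by (4.4), and induction gives $Z_j\le C(j+1)^b$. By Lemma 10(1),
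$$\|U_j-u\|_{L^s(B_1)}\le C\sum_{i\ge j}(2^{-i}Z_i)^{1/s}\le C\big(2^{-j}(j+1)^b\big)^{1/s}.$$

The conclusion is trivial for $t<2C_0$. Otherwise let $j$ be the largest integer with $2C_02^{aj}\le t$. Then $|U_j|\le t/2$ on $B_1$, and Chebyshev's inequality gives
$$|\{z\in B_1:|u|>t\}|\le Ct^{-s}2^{-j}(j+1)^b\le Ct^{-s-1/a}\ln^b(e+t).$$
Since $s+1/a=p_*$, the proof is complete. ∎

*Proof of Theorem 3(1).* By covering, scaling, mollification and lower semicontinuity, it suffices to treat normalized $u$ on $B_1$. The first estimate in (2.2) follows from Corollary 12 and Proposition 13 with $b=m-1$.

Since $p_*>2$, that estimate and a covering give $\|u\|_{L^2(B_3)}\le C$. Test the identity $\Delta(U_j^2)=2U_j\Delta U_j+\frac12|\nabla U_j|^2$ against a cutoff function supported in $B_2$. Corollary 12 then gives $\|\nabla U_j\|^2_{L^2(B_1)}\le C(j+1)$. By Lemma 10(1),
$$\|\nabla(U_j-U_{j+1})\|_{L^1(B_1)}\le C2^j\int_{B_1}\theta_j\le C2^{-j}.$$
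Hölder's inequality now bounds $\|\nabla(U_j-U_{j+1})\|_{L^q(B_1)}$ by $C2^{-j(2/q-1)}(j+1)^{1/2}$. This is summable for $q<2$. ∎

## Chapter 5. Maximum principle

### 5.1. Volume and capacity

For extremal functions, the comparison principle allows us to take $b=0$ in Proposition 13.

*Proof of Theorem 3(2).* We may assume that $E$ is compact and $|E|>0$. The two sides of (2.3) scale alike, so we may also assume $\Omega\subset B_1$. For $R\ge13$ let $h$ be the function in (P2), and put
$$\gamma=\mu_m[h](B_R)=\operatorname{cap}(E,B_R)\le\operatorname{cap}(E,\Omega).$$

The Hessian of $-|z|^{-a}$ is a positive multiple of a matrix $D$ as in the proof of Lemma 10. Hence $G=\max\{-1,-|z|^{-a}\}$ is $m$-subharmonic, and $h\ge G$. The number $\delta=-\sup_{B_3}h$ is positive by the maximum principle, and it is nondecreasing in $R$. Fix $R$ so large that $4(R-2)^{-a}<\delta$.

Since $h<\delta G/2$ on $B_3$, (P1) gives $(\delta/2)^m\mu_m[G](B_3)\le\gamma$. Here $\mu_m[G](B_3)>0$, since otherwise (P1) would force $G\ge-3^{-a}$ in $B_3$. Choose $x\in B_3$ with $h(x)>-2\delta$. The mean value inequality on $B(x,9)$ gives
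$$\|h\|_{L^1(B_6)}\le C\delta\le C\gamma^{1/m}.$$

Let $w$ be the convolution of $h$ with a radial mollifier supported in $B_1$, and let $W_j=P_{2^{-j}}*w$. Then $h\le W_j\le0$ on $B_{R-2}$. Near $\partial B_{R-2}$ we have $2h\ge2G>-\delta/2\ge W_j-\delta/2$. On $B_2$ we have $2h\le h-\delta<W_j-\delta/2$. So (P1) gives
$$\mu_m[W_j](B_2)\le2^m\gamma,\qquad j\ge0.$$
By (1.1), Proposition 13 applies to $w/(C\gamma^{1/m})$ with $b=0$. It gives $|B_1\cap\{w<-\frac12\}|\le C\gamma^{p_*/m}$. As the mollifier shrinks, $w\to-1$ a.e. on $E$. Since $p_*/m=\frac n{n-m}$, this proves (2.3). ∎

### 5.2. DeGiorgi iteration

Let $u$ be bounded and $m$-subharmonic in $\Omega$, with $\liminf u\ge0$ at $\partial\Omega$, and set $V(s)=|\{u<-s\}|$. If $-1\le v\le0$ is $m$-subharmonic, $s\ge0$ and $t>0$, then
$$\{u<-s-t\}\subset\{u<tv-s\}\subset\{u<-s\}.$$
Following Kołodziej [K], apply (P1) on the middle set and take the supremum over $v$. With (2.3) this gives
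$$t^m\,V(s+t)^{1-\frac mn}\le C_1\,\mu_m[u](\{u<-s\}).\tag{5.1}$$
For the densities in Theorem 4, this inequality gains no power of $V$. As in [KRSS], we ask only for geometric decay along a summable sequence of level increments.

*Proof of Theorem 4.* The case $f=0$ is (P1). By homogeneity we may assume $\|f\|_{\Psi_\alpha}=1$, so that $\int\Psi_\alpha(f)\le1$. Let $f^*$ be the decreasing rearrangement of $f$, and define
$$V_k=2^{-k}|\Omega|,\qquad t_k^m=C_1V_{k+1}^{\frac mn-1}\int_0^{V_k}f^*,\qquad s_k=\sum_{i<k}t_i .$$
By (5.1) and induction, $V(s_k)\le V_k$. Thus $u\ge-\sum t_k$ almost everywhere, and hence everywhere by subharmonicity. It remains to bound $\sum t_k$.

Put $p=n/m$ and $\varepsilon=(p-1)/2$. Hölder's inequality gives
$$t_k^n=CV_k^{1-p}\Big(\int_0^{V_k}f^*\Big)^p\le C\int_0^{V_k}f^*(r)^p\Big(\frac r{V_k}\Big)^{\varepsilon}dr .$$
Summing in $k$,
$$\sum_k(k+1)^\alpha t_k^n\le C\int_0^{|\Omega|}f^*(r)^p\ln^\alpha\frac{2|\Omega|}r\,dr .$$
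Where $f^*(r)^p\le r^{-1/2}$, the last integrand is dominated by a fixed integrable function. Elsewhere it is at most $C\Psi_\alpha(f^*(r))$. So the integral is at most $C$. Finally,
$$\sum_kt_k\le\Big(\sum_k(k+1)^\alpha t_k^n\Big)^{\frac1n}\Big(\sum_k(k+1)^{-\frac\alpha{n-1}}\Big)^{\frac{n-1}n}\le C,$$
because $\alpha>n-1$. ∎

# Part 3. Geometric theory

It remains to prove (2.1). We first determine how a boundary point of $\Gamma_m$ can be an average of points of $\Gamma_m$. We then combine the answer with the relations (4.2).

## Chapter 6. Faces of the Gårding cone

The next lemma is a special case of Renegar's description of the faces of derivative cones [R]. We include a proof, whose second half adapts his counting of multiplicities.

**Lemma 14.** *Let $A\in\partial\Gamma_m$, and suppose that $B$ and $A-B$ lie in $\Gamma_m$.*

1. *If $A$ is nonnegative, then so is $B$.*
2. *If $A$ is not nonnegative, then $A$ has rank at least two and $B$ is a multiple of $A$.*

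*Proof.* We use two elementary facts about a Hermitian matrix $X$. If all $\sigma_k(X)\ge0$, then $X\ge0$. Also,
$$\sigma_k(X)=\sigma_{k+1}(X)=0\ \Longrightarrow\ \operatorname{rank}X<k,\qquad 1\le k<n.\tag{6.1}$$
Indeed, for a polynomial with only real zeros, a multiple zero of the derivative is a zero of the polynomial. Apply this repeatedly to the derivatives of $\det(tI+X)$.

(1) Since $A\ge0$ and $\sigma_m(A)=0$, the kernel of $A$ contains a subspace $V$ of codimension $m-1$. By (A2), the compressions of $B$ and $A-B$ to $V$ have nonnegative trace. Hence $\operatorname{tr}B|_V=0$.

Let $e\perp V$ be a unit vector and $W=V\oplus\mathbb Ce$. By (A2), $B|_W\in\Gamma_2$, so
$$\|B|_W\|\le\operatorname{tr}B|_W=\langle Be,e\rangle .$$
All other entries of $B|_W$ therefore vanish. As $e$ is arbitrary, $V\subset\ker B$. Thus $\sigma_k(B)=0$ for $k\ge m$, and $B\ge0$.

(2) The matrix $A$ has a negative eigenvalue and nonnegative trace, so its rank is at least two. If $\sigma_{m-1}(A)$ or $\sigma_{m+1}(A)$ vanished, (6.1) would give $A\ge0$. So $A$ is interior to $\Gamma_{m-1}$, and $\sigma_{m+1}(A)\ne0$.

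For $0\le s\le1$, (A1) gives $0\le\sigma_m(A-sB)\le\sigma_m(A)=0$. Hence the polynomial $\sigma_m(tA-B)$ vanishes identically.

Let $t_1,\dots,t_\nu$ be the distinct zeros of $\sigma_{m-1}(tA-B)$, which are real by (A1). By (6.1), $X_i=t_iA-B$ has rank $\rho_i\le m-2$. Expanding in principal minors, in a basis that diagonalizes $X_i$, gives for $\rho_i\le k\le n$
$$\sigma_k(X_i+sA)=s^{k-\rho_i}\Big(\sigma_{\rho_i}(X_i)\,\sigma_{k-\rho_i}\big(A|_{\ker X_i}\big)+O(s)\Big),$$
where $\sigma_0=1$. For $k=m-1$ the leading coefficient is nonzero by (A2). Counting the zeros of $\sigma_{m-1}(tA-B)$ therefore gives $\sum_i(m-1-\rho_i)=m-1$.

The polynomial $\sigma_{m+1}(tA-B)$ has degree $m+1$, and counting its zeros gives
$$m+1\ge\sum_i(m+1-\rho_i)=m-1+2\nu .$$
So $\nu=1$ and $\rho_1=0$, which means that $B=t_1A$. ∎

## Chapter 7. The subrepresentation inequality

The relations (4.2) prevent a complex Hessian from concentrating along a ray of rank two or more. This is an instance of the wave cone principle of Murat and Tartar (compare [DR]).

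To make it quantitative we use the Łojasiewicz inequality [BCR, Corollary 2.6.7]: if $F,G$ are continuous semialgebraic functions on a compact semialgebraic set, and $G$ vanishes wherever $F$ does, then $|G|^{N+1}\le C|F|$ for some $C$ and some integer $N\ge0$.

**Lemma 15.** *There are constants $C,N$, depending only on $n$ and $m$, with the following property. Let $u$ be smooth and $m$-subharmonic near $\overline{B_1}$, and put $A=\int_{B_1}Hu$ and $J=\int_{B_1}\sum u_{j\bar k}z_j\bar z_k$. Then*
$$J\ge-\eta\operatorname{tr}A-C\eta^{-N}\kappa(A),\qquad0<\eta\le1 .$$

*Proof.* The set
$$\mathcal Z=\{(z,X):|z|\le1,\ X\in\Gamma_m,\ \operatorname{tr}X=1\}$$
is semialgebraic. It is compact because $\|X\|\le\operatorname{tr}X$ on $\Gamma_m$. Consider the polynomial map
$$\Pi(z,X)=\Big(X,\ \sum_{j,k}X_{j\bar k}z_j\bar z_k,\ \big(g_{kl}(z)X_{i\bar j}-g_{il}(z)X_{k\bar j}\big)_{i,j,k,l}\Big).$$
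Let $\mathcal K$ be the set of pairs $(A,J)$ such that $(A,J,0)$ lies in the convex hull of $\Pi(\mathcal Z)$. By the theorems of Carathéodory and Tarski–Seidenberg, $\mathcal K$ is compact and semialgebraic. The function $\kappa$ is also semialgebraic.

**Claim.** If $(A,J)\in\mathcal K$ and $\kappa(A)=0$, then $J\ge0$.

Write $(A,J,0)=\sum_\nu\lambda_\nu\Pi(z^\nu,X^\nu)$ as a finite convex combination with all $\lambda_\nu>0$. Lemma 14 applies to each $B=\lambda_\nu X^\nu$. If $A\ge0$, then every $X^\nu\ge0$, and so $J\ge0$.

Otherwise every $X^\nu$ equals $A$, and $\operatorname{rank}A\ge2$. The matrix $M_{kl}=\sum_\nu\lambda_\nu g_{kl}(z^\nu)$ then satisfies $M_{kl}A_{i\bar j}=M_{il}A_{k\bar j}$. Thus each column of $M$ is parallel to each column of $A$, which forces $M=0$. This means that
$$\sum_\nu\lambda_\nu\bar z_k^\nu z_l^\nu=\beta\,\delta_{kl},\qquad\text{where }\beta=\sum_\nu\lambda_\nu(1-|z^\nu|^2)\ge0 .$$
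Hence $J=\beta\operatorname{tr}A\ge0$, and the claim is proved.

The Łojasiewicz inequality now gives $(J_-)^{N+1}\le C\kappa(A)$ on $\mathcal K$, where $J_-=\max\{-J,0\}$. Distinguishing the cases $J_-\le\eta$ and $J_->\eta$, we get
$$J_-\le\eta+C\eta^{-N}\kappa(A)\quad\text{on }\mathcal K.$$

Now let $u$ be as in the statement. Note that $Hu=0$ wherever $\Delta u=0$. So the case $\operatorname{tr}A=0$ is trivial, and we may assume $\operatorname{tr}A=1$. By (4.2), $(A,J,0)$ is the average of $\Pi(z,Hu/\Delta u)$ with respect to the probability measure $\Delta u\,dz$ on $B_1$. Therefore $(A,J)\in\mathcal K$. ∎

**Proposition 16.** *The subrepresentation inequality (2.1) holds for $\Gamma_m$.*

*Proof.* Let $2^{-j-2}\le r\le2^{-j-1}$ and $A_r=r^{2-2n}\int_{B(x,r)}Hu$. Apply Lemmas 10(2) and 15 to the function $u(x+rz)$. At the point $x$ this gives
$$-r\theta'(r)\le2c\,\eta\operatorname{tr}A_r+C\eta^{-N}\kappa(A_r).$$
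On $B(x,r)$ we have $r^{2-2n}\le C4^{-j}P_{2^{-j}}(x-\cdot)$. So (4.1) gives $\operatorname{tr}A_r\le C\theta_j$ and $\kappa(A_r)\le C4^{-j}\kappa_j$. Integrating with respect to $dr/r$ yields
$$\theta_{j+2}-\theta_{j+1}\le C\eta\,\theta_j+C\eta^{-N}4^{-j}\kappa_j .$$
Replacing $\eta$ by $\eta/C$ gives (2.1). ∎

## Chapter 8. Geometric theorems

### 8.1. Proofs of the positive results

By Proposition 16, Theorems 3 and 4 hold unconditionally.

*Proof of Theorem 5.* The estimates are Theorem 3(1). The ranges cannot be enlarged, since $-|z|^{-a}\notin L^{p_*}_{loc}$ and $\ln|z_1|\notin W^{1,2}_{loc}$. ∎

*Proof of Theorem 6.* The inequality (2.3) is Theorem 3(2). Take $s=t=2^k$ in (5.1), multiply by $2^k$, and sum over $k\in\mathbb Z$:
$$\sum_k2^{k(m+1)}V(2^{k+1})^{1-\frac mn}\le2C_1\int_\Omega(-u)\,d\mu_m[u].$$
Put $q=\frac{n(m+1)}{n-m}$. Since $\frac n{n-m}>1$,
$$\int_\Omega|u|^q\le C\sum_k2^{kq}V(2^{k+1})\le C\Big(\sum_k2^{k(m+1)}V(2^{k+1})^{1-\frac mn}\Big)^{\frac n{n-m}}.$$
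These two inequalities give (2.4). ∎

*Proof of Theorem 7(1).* Let $f_k=\min\{f,k\}$, and let $u_k$ be the solution from (P3) with data $f_k$ and $g$. For $l>k$, let $w$ be the solution with data $f_l-f_k$ and $0$. By superadditivity and (P1), $u_k+w\le u_l\le u_k$. Theorem 4 gives
$$\|u_l-u_k\|_\infty\le C\|f-f_k\|_{\Psi_\alpha}^{1/m},$$
which tends to $0$ by dominated convergence. The uniform limit of the $u_k$ is a solution, and it is unique by (P1). ∎

### 8.2. An unbounded solution

*Proof of Theorem 7(2).* Let $\rho=e^{-e}$ and $\ell=\ln(1/|z|)$, and define
$$u(z)=-\ln\ln\ell,\qquad0<|z|\le\rho .$$
This is a convex increasing function of $\ln|z|$, so it is plurisubharmonic. It vanishes on $\partial B_\rho$ and tends to $-\infty$ at the origin. Differentiation gives $\|Hu\|\le C|z|^{-2}(\ell\ln\ell)^{-1}$.

Let $f=S(Hu,\dots,Hu)$. Then $\ln(e+f)\le C\ell$, and in polar coordinates
$$\int_{B_\rho}\Psi_{n-1}(f)\le C\int_e^\infty\frac{d\ell}{\ell\,(\ln\ell)^n}<\infty .$$

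Suppose that $v$ is a bounded $m$-subharmonic solution of $\mu_m[v]=f\,dz$ in $B_\rho$. We may assume $v\le0$. For $\varepsilon>0$, the function $w=v+\varepsilon\ln(|z|/\rho)$ satisfies $\mu_m[w]\ge\mu_m[u]$ away from the origin. Since $u=o(\ell)$, we have $w\le u$ at the boundary of the annulus $\{r<|z|<\rho\}$ for all small $r$. By (P1), $w\le u$ in the punctured ball. Letting $\varepsilon\to0$ gives $v\le u$, which contradicts the boundedness of $v$. ∎
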